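# Tight XP Approximation of Generalised Hypertree Width and a Constant Factor for Fractional Hypertree Width

Claude

*Autonomous unpublished manuscript*

## Abstract

Deciding whether a hypergraph has generalised hypertree width (ghw) or fractional hypertree width (fhw) at most $k$ is NP-hard already for $k=2$. On unrestricted hypergraphs one therefore relies on approximations that run in polynomial time for each fixed $k$. For ghw the standard one is hypertree width (hw), which satisfies $\mathit{hw}\le 3\,\mathit{ghw}+1$. For fhw the best known guarantee is width $O(k\log^2k)$.

We show that hypertree width is an optimal approximation of ghw up to an additive constant: for every fixed $k\ge7$ it is NP-hard to distinguish $\mathit{ghw}(H)\le k$ from $\mathit{ghw}(H)\ge 3k-12$. The same construction shows unconditionally that the factor 3 between hw and ghw cannot be lowered. We also give a constant factor approximation for fhw. For every fixed $k$, it runs in polynomial time and either finds a decomposition of fractional width at most $6k$ or establishes that $\mathit{fhw}(H)>k$.

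## 1 Introduction

The *generalised hypertree width* of a tree decomposition is the largest number of hyperedges needed to cover one of its bags. Allowing fractional covers gives *fractional hypertree width*. Given a decomposition of either kind, Boolean conjunctive queries and constraint satisfaction problems can be solved in polynomial time, with an exponent governed by the width [8, 11]. Any factor lost in finding the decomposition thus reappears in the exponent of the final algorithm.

Lanzinger and Razgon [14] gave an FPT approximation of ghw for hypergraphs whose edges have small intersections. As they point out, some restriction is necessary, because ghw inherits the FPT inapproximability of Set Cover. For arbitrary hypergraphs the natural goal is an XP algorithm, that is, one that runs in polynomial time for each fixed $k$. We ask for which functions $f$ the following problem has one.

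> **$f$-ApproxGHW**
>
> *Input:* A hypergraph $H$ and a positive integer $k$.
>
> *Parameter:* $k$.
>
> *Output:* A tree decomposition of $H$ with ghw at most $f(k)$, or **Reject**, which is allowed only if $\mathit{ghw}(H)>k$.

Hypertree width can be computed in XP time [8], and Adler, Gottlob and Grohe [3] proved that $\mathit{ghw}(H)\le \mathit{hw}(H)\le 3\,\mathit{ghw}(H)+1$. Hence $f(k)=3k+1$ is achievable. Our main result is that only the additive term can be improved, unless P = NP.

**Theorem 1.** *For every fixed integer $k\ge7$, it is NP-hard to distinguish hypergraphs with $\mathit{ghw}(H)\le k$ from hypergraphs with $\mathit{ghw}(H)\ge 3k-12$.*

This limits every tractable substitute for ghw. Let $w\ge \mathit{ghw}$ be an integer parameter such that $w(H)\le j$ is decidable in polynomial time for each fixed $j$. Unless P = NP, for every $k\ge7$ some hypergraph has $\mathit{ghw}(H)\le k$ and $w(H)\ge3k-12$. Otherwise, testing $w(H)\le 3k-13$ would solve the problem in Theorem 1. For hypertree width itself, no complexity assumption is needed.

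**Theorem 2.** *For every integer $k\ge 7$, there is a hypergraph $H$ with $\mathit{ghw}(H)\le k$ and $\mathit{hw}(H)\ge3k-12$.*

Our third result is that a constant factor is also attainable for fhw. Define $f$-ApproxFHW like $f$-ApproxGHW, with fhw in place of ghw and with rational $k\ge1$.

**Theorem 3.** *On hypergraphs with $n$ vertices, $6k$-ApproxFHW can be solved in time $(2k)^{O(k^2)}\,n^{2k}\,\mathit{poly}(H)$.*

**Related Work.** Gottlob, Miklós and Schwentick [10] proved that deciding $\mathit{ghw}(H)\le3$ is NP-hard. This was later extended to width 2, for both ghw and fhw [7]. These reductions separate ghw at most $k$ from ghw at least $k+1$. Several tractable parameters between ghw and hw have been proposed, including component hypertree width [10] and soft hypertree width [13]. By Theorem 1, none of them has an asymptotic ratio below 3 unless P = NP. Earlier examples separating hw from ghw have $(\mathit{ghw},\mathit{hw})$ equal to $(2,3)$ [3] or $(3,4)$ [1], and the difference is known to be unbounded [1].

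Under bounded intersections, both ghw and fhw can be computed exactly in XP time [7]. If edges pairwise share at most $d$ vertices, the algorithm of [14] finds a decomposition of ghw $O(k^2(k+d))$ in FPT time. Exact FPT algorithms exist when rank and degree are also parameters [15].

For fhw on arbitrary hypergraphs, Marx [16] obtained width $O(k^3)$ in XP time. Korchemna, Lokshtanov, Saurabh, Surianarayanan and Xue [12] improved this to $O(k\log^2k)$. To our knowledge, no constant ratio was known.

Our algorithm follows the scheme of Robertson and Seymour [18]. Its separator routine builds on the 8-approximation of tree-independence number by Dallard, Fomin, Golovach, Korhonen and Milanič [6]. From them we take three steps: confining the separator to a few bags of a known decomposition (also used in [12]), guessing a set that dominates the remaining vertices of these bags, and rounding a linear program at $1/2$. We add the balance requirement to the linear program, in a form that survives rounding without loss.

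The lower bound uses three known devices. Matchings between two cliques encode choices in [10, 7]. Adler [2] simulated a graph with a separate family of covering sets by a single hypergraph. The list form of soundness in Appendix A appears in the work of Barto and Kozik [5].

**Structure of the paper.** Section 2 fixes notation. Section 3 states the intermediate results and derives Theorem 1 from them. Section 4 proves Theorem 3, and Section 5 analyses the hypergraphs behind the lower bounds. Section 6 lists open questions. Appendix A contains the initial reduction, and Appendix B proves Theorem 2.

## 2 Preliminaries

We write $[j]=\{1,\dots,j\}$. A *weak partition* is a partition whose parts may be empty. Every vertex of a hypergraph is assumed to lie in some edge. Two distinct vertices are *adjacent* if some edge contains both. Paths, connected sets, cliques and independent sets refer to this adjacency. For $U\subseteq V(H)$, let $N(U)$ be the set of vertices outside $U$ with a neighbour in $U$, and let $N[U]=U\cup N(U)$. The largest size of an independent subset of $U$ is $\alpha(U)$.

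For $\gamma\colon E(H)\to\mathbb Q_{\ge0}$, put $|\gamma|=\sum_e\gamma(e)$ and $\gamma(v)=\sum_{e\ni v}\gamma(e)$. We say that $\gamma$ *covers* $U$ if $\gamma(v)\ge1$ for all $v\in U$. The least weight $|\gamma|$ of such a cover is $\rho^*(U)$. An edge contains at most one vertex of an independent set, so $\alpha(U)\le\rho^*(U)$.

A *tree decomposition* (TD) $(T,B)$ assigns a bag $B(x)\subseteq V(H)$ to each node $x$ of a tree $T$. Every edge must lie in a bag, and for every vertex $v$ the nodes whose bags contain $v$ must form a non-empty subtree $T_v$. The *fractional width* of the TD is $\max_x\rho^*(B(x))$.

A *generalised hypertree decomposition* (GHD) $(T,B,\lambda)$ also gives sets $\lambda(x)\subseteq E(H)$ with $B(x)\subseteq\bigcup\lambda(x)$. Its width is $\max_x|\lambda(x)|$. A *hypertree decomposition* is a rooted GHD that satisfies the *special condition*: if a vertex of $\bigcup\lambda(x)$ occurs in the bag of a descendant of $x$, then it lies in $B(x)$. The minimum widths of these three kinds of decomposition are $\mathit{fhw}(H)$, $\mathit{ghw}(H)$ and $\mathit{hw}(H)$, respectively.

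We write $xTy$ for the path from $x$ to $y$ in $T$, including its ends. The *median* of three nodes is the unique node on all three paths between them. We use two standard facts.

- **(T1)** If $Q$ is a connected set of vertices, then the nodes whose bags meet $Q$ form a subtree $T_Q$.
- **(T2)** If a family of subtrees of a tree has no $j+1$ pairwise disjoint members, then some set of at most $j$ nodes meets every member. In particular, pairwise intersecting subtrees share a node, and every clique lies in a bag.

Our source of hardness is the PCP theorem combined with parallel repetition.

**Proposition 4** ([4, 17]). *For every $\varepsilon>0$ there is a finite set $\Sigma$ for which the following is NP-hard. Given a list of constraints, each on two distinct variables with domain $\Sigma$, distinguish the case that some assignment satisfies all constraints from the case that every assignment satisfies less than an $\varepsilon$ fraction of them.*

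## 3 High-level Overview of the Proofs

The lower bound passes through an intermediate problem. There is a sequence of slots, and each of a number of *ties* must be held, from the left or from the right, throughout an interval of slots. The available *options* say which ties can be held together.

**Definition 5.** A *chord* $\Gamma$ with $M\ge1$ slots consists of a finite set of *ties* and a finite set of *options*. Each tie has a *window* $[a,b]$, where $1\le a\le b\le M$ are integers. Each option $o$ specifies two sets of ties, $o^-$ and $o^+$.

1. $\Gamma$ is *passable* if there are options $o_1,\dots,o_M$ such that every tie lies in $o_m^-$ for all $m$ in its window, or lies in $o_m^+$ for all $m$ in its window.
2. A *$q$-schedule* is a sequence $O_1,\dots,O_M$ of sets of at most $q$ options each, such that every tie with window $[a,b]$ lies in $o^-$ for some $o\in O_a$, or in $o^+$ for some $o\in O_b$.

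A passable chord has a 1-schedule. Allowing any constant number of options per slot leaves the problem hard.

**Theorem 6.** *For every fixed integer $q\ge1$, it is NP-hard to distinguish passable chords from chords that have no $q$-schedule.*

The proof, in Appendix A, repeats one constraint system at $q+1$ nested scales. A schedule can evade the constraints at some scales, but not at all of them.

The main step turns this gap into a gap in width.

**Theorem 7.** *Given a chord $\Gamma$ and an integer $r\ge1$, one can construct, in time polynomial in $r$ and the size of $\Gamma$, a hypergraph $H_r(\Gamma)$ such that:*

1. *if $\Gamma$ is passable, then $\mathit{ghw}(H_r(\Gamma))\le r+4$;*
2. *if $\mathit{ghw}(H_r(\Gamma))<3r$, then $\Gamma$ has a $3r$-schedule.*

Theorem 1 follows from Theorems 6 and 7 with $r=k-4$ and $q=3r$.

The hypergraph $H_r(\Gamma)$ is built on a long row of cliques, called *stations*. Covering a station costs $r$ edges, while one side of an option costs a single edge. Many short copies of $\Gamma$ are laid end to end along the row, and one long copy spans them all. If $\Gamma$ is passable, we can sweep the row using one station and four sides of options at a time. If $\Gamma$ has no $3r$-schedule, each short copy forces some bag to use a second station nearby, and the long copy then forces a third. Section 5 proves this for arbitrary decompositions, which need not follow the row.

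For Theorem 3 we use iterative compression, which supplies a decomposition of slightly too large width. With its help we solve the following problem.

> **FracSep**
>
> *Input:* A hypergraph $H$ with $n$ vertices, a rational $k\ge1$, a TD of $H$ with at most $n$ nodes and fractional width at most $6k+1$, and a non-empty connected set $C$ with $\rho^*(N(C))\le4k$.
>
> *Output:* A set $S\subseteq N[C]$ such that $S\cap C\neq\emptyset$, $\rho^*(S)\le2k$, and $\rho^*(N(C'))\le4k$ for every connected component $C'$ of $C\setminus S$. Alternatively **Reject**, which is allowed only if $\mathit{fhw}(H)>k$.

**Theorem 8.** *FracSep can be solved in time $(2k)^{O(k^2)}\,n^{2k}\,\mathit{poly}(H)$.*

## 4 Algorithmic Details

### 4.1 From Separators to Decompositions (Theorem 3)

Fix $H$, $k$ and a TD as in the input of FracSep, and consider the following procedure.

> **Algorithm 1:** $\mathit{Decompose}(C)$
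>
> 1. Solve FracSep for $C$. If it rejects, stop and reject. Otherwise let $S$ be its output.
> 2. Create a root with bag $N(C)\cup S$.
> 3. For each component $C'$ of $C\setminus S$, attach the root of $\mathit{Decompose}(C')$ as a child.

*Proof of Theorem 3, assuming Theorem 8.* The output conditions of FracSep make every recursive call valid, and they give $\rho^*(N(C)\cup S)\le6k$.

We claim that, unless it rejects, $\mathit{Decompose}(C)$ returns a TD of the subhypergraph induced by $N[C]$, with at most $|C|$ nodes and with $N(C)$ in its root bag. We use induction on $|C|$. The bound on the number of nodes follows from $S\cap C\ne\emptyset$. An edge of the induced subhypergraph either meets some $C'$ and lies in $N[C']$, or lies in the root bag. A vertex of $C'$ occurs only in the subtree built for $C'$. Any other vertex occurring in that subtree belongs to $N(C')\subseteq N(C)\cup S$, so it lies in the bags of both the root and the corresponding child. This proves the claim.

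Now order the vertices as $v_1,\dots,v_n$, and let $H_i$ be the subhypergraph induced by $\{v_1,\dots,v_i\}$. For subsets of $V(H_i)$, the value of $\rho^*$ is the same in $H_i$ and in $H$. In particular $\mathit{fhw}(H_i)\le \mathit{fhw}(H)$.

Start with the one-bag TD of $H_1$. Given a TD of $H_{i-1}$ with fractional width at most $6k$ and at most $i-1$ nodes, add $v_i$ to every bag. This gives a TD of $H_i$ of fractional width at most $6k+1$. Use it to run Algorithm 1 on each component of $H_i$, and join the resulting roots by a path. A rejection shows that $\mathit{fhw}(H)>k$. Otherwise we have a TD of $H_i$ with fractional width at most $6k$ and at most $i$ nodes. In total, FracSep is called at most $n^2$ times. ∎

### 4.2 Finding Separators by Linear Programming (Theorem 8)

Fix an instance of FracSep, and put $U=N[C]$ and $W=N(C)$. Call a weak partition $S^*,V_1,V_2,V_3$ of $U$ *good* if

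- $\rho^*(S^*)\le k$ and $S^*\cap C\ne\emptyset$,
- no edge of $H$ meets two of the sets $V_i$, and
- $\rho^*(W\cap V_i)\le2k$ for each $i\in[3]$.

**Lemma 9.** *If $\mathit{fhw}(H)\le k$, then a good partition exists.*

*Proof.* Let $(T,B)$ have fractional width at most $k$, and let $\gamma$ cover $W$ with $|\gamma|\le4k$. For every $v\in U$, the subtree $T_v$ meets $T_C$. By (T2), every edge $e$ that meets $U$ therefore has a node of $T_C$ whose bag contains $e\cap U$. Fix one such node and call it the *home* of $e$.

Give each node of $T_C$ the total $\gamma$-weight of the edges whose home it is. Let $t$ be a weighted centroid of $T_C$, so that each component of $T_C-t$ has weight at most $2k$. Arrange these components into three possibly empty groups, each of weight at most $2k$. To do so, start with one group per component and merge the two lightest groups as long as there are at least four.

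Put $S^*=B(t)\cap U$. This set meets $C$ because $t\in T_C$. For $v\in U\setminus S^*$, the subtree $T_v\cap T_C$ lies in one component of $T_C-t$. Place $v$ in $V_i$ if that component is in group $i$. Every edge that meets $V_i$ has its home in group $i$. Hence no edge meets two of the $V_i$, and restricting $\gamma$ to the edges that meet $V_i$ gives a cover of $W\cap V_i$ of weight at most $2k$. ∎

A *guess* is a pair $(R,\chi)$ with $W\subseteq R\subseteq U$ and $\chi\colon R\to[3]$. It *fits* a good partition if $S^*\subseteq R$ and $\chi(v)=i$ for all $i\in[3]$ and $v\in R\cap V_i$. The values of $\chi$ on $S^*$ are unrestricted. The next lemma adapts the branching of [6].

**Lemma 10.** *In time $(2k)^{O(k^2)}\,n^{2k}\,\mathit{poly}(H)$, one can compute a list of guesses that contains a fitting guess for every good partition.*

*Proof.* Let $j=\lfloor k\rfloor$ and fix a good partition. In the TD given in the input, vertices with disjoint subtrees are non-adjacent. Since $\alpha(S^*)\le j$, fact (T2) shows that $S^*$ lies in the union of $j$ bags, not necessarily distinct. We try all choices of these bags, of which there are at most $n^j$. For each choice, let $R$ consist of $W$ and the vertices of $U$ in the chosen bags. Then
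$$\alpha(R)\le\rho^*(R)\le 4k+k(6k+1).$$

Next we build a coloured set $I\subseteq R$, starting with $I=\emptyset$. As long as $R\setminus N[I]$ has an independent set $J$ of size $j+1$, we find one by exhaustive search. We then branch over all ways to add one vertex of $J$ to $I$ with a colour from $[3]$. The set $I$ stays independent, so the branching has depth at most $\alpha(R)$. Once $\alpha(R\setminus N[I])\le j$, we branch a final time, over all ways to add at most $j$ coloured vertices of $R\setminus N[I]$.

At each leaf we output $(R,\chi)$, where $\chi(v)$ is the colour of some vertex of $I\cap N[\{v\}]$, or 1 if there is no such vertex. The number of leaves is at most
$$n^j\,(3j+3)^{6k^2+5k}\,(3n+1)^j,$$
and each search for $J$ inspects at most $n^{j+1}$ sets. This gives the time bound.

Consider a choice of $R$ with $S^*\subseteq R$. Every set $J$ has a vertex outside $S^*$, because $\alpha(S^*)\le j$. Follow the branch that always adds such a vertex, and that in the final step adds a maximal independent subset of $R\setminus(N[I]\cup S^*)$. On this branch, give each added vertex of $V_i$ the colour $i$. At the end, $I\cap S^*=\emptyset$ and $R\setminus S^*\subseteq N[I]$. Adjacent vertices of $U\setminus S^*$ lie in the same $V_i$, so the resulting guess fits. ∎

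*Proof of Theorem 8.* For each listed guess $(R,\chi)$ and each $c\in R\cap C$, we solve a linear program of polynomial size. Its unknowns are four functions $\delta,\gamma_1,\gamma_2,\gamma_3\colon E(H)\to\mathbb Q_{\ge0}$, and its constraints are as follows.

- **(L1)** $\delta(c)\ge1$, $|\delta|\le k$, and $|\gamma_i|\le2k$ for $i\in[3]$.
- **(L2)** $\delta(u)+\delta(v)\ge1$ whenever $u,v\in R$ satisfy $\chi(u)\ne\chi(v)$ and are joined by a path within $U$ that has no inner vertex in $R$.
- **(L3)** $\delta(v)+\gamma_{\chi(v)}(v)\ge1$ for every $v\in W$.

If none of these programs is feasible, we reject. To see that this is correct, suppose $\mathit{fhw}(H)\le k$. Take a good partition, a listed guess that fits it, and $c\in S^*\cap C$. Let $\delta$ be an optimal cover of $S^*$, and let $\gamma_i$ be an optimal cover of $W\cap V_i$. Then (L1) and (L3) hold. If a pair $u,v$ violated (L2), neither vertex would lie in $S^*$. As $S^*\subseteq R$, their path would join two different sets $V_i$ within $U\setminus S^*$, which is impossible.

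If some program has a solution, we output
$$S=\{v\in R\mid \delta(v)\ge 1/2\}.$$
This set contains $c$ and is covered by $2\delta$. So $S\cap C\neq\emptyset$ and $\rho^*(S)\le2k$.

Let $C'$ be a component of $C\setminus S$. Then $N(C')\setminus S\subseteq W\subseteq R$. Any two vertices of $N(C')\setminus S$ are joined by a path whose inner vertices lie in $C'$. Every vertex $v\in R$ on this path has $\delta(v)<1/2$. By (L2), consecutive vertices of $R$ along the path have the same colour. Thus all of $N(C')\setminus S$ has one colour $i$, which we choose arbitrarily if this set is empty.

The function $\gamma_i+2\delta$ covers $N(C')\setminus S$ by (L3), and it also covers $S$. Therefore $\rho^*(N(C'))\le2k+2k=4k$. ∎

## 5 Combinatorial Statements

This section proves Theorem 7. Fix $r\ge1$ and a chord $\Gamma$ with $M$ slots.

### 5.1 The Construction (Theorem 7, Part 1)

Put $\ell=2M$ and $L=7\ell M$. The integers $0,\dots,L$ are called *positions*. The intervals $[j\ell,(j+1)\ell]$, for integers $0\le j<7M$, are called *blocks*. We place copies of $\Gamma$ along the positions, each specified by *marks* $p_0<\dots<p_M$.

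- Every block $[s,t]$ carries a *short copy*, with marks $p_m=s+2m$.
- There is one *long copy*, with marks $p_m=7\ell m$.

*Slot $m$* of a copy is the open interval $(p_{m-1},p_m)$. A slot of a short copy contains exactly one position. A slot of the long copy spans seven blocks.

We first define a graph $G$, in which every vertex $v$ has an interval $J(v)$ of positions.

- Every half-integer $z\in\{\frac12,\frac32,\dots,L-\frac12\}$ is a vertex, called a *link*, with $J(z)=\{z-\frac12,z+\frac12\}$.
- For every copy and every tie $\tau$ with window $[a,b]$, there are two new vertices $\tau^-$ and $\tau^+$, with $J(\tau^-)=[p_0,p_{a-1}]$ and $J(\tau^+)=[p_b,p_M]$.

Two distinct vertices are adjacent if their intervals intersect. In addition, $\tau^-$ is adjacent to the vertex $\tau^+$ of the same copy.

The *station* at position $i$ is the clique $K_i=\{v\mid i\in J(v)\}$. In each copy, an option $o$ defines two *option sets*, $\{\tau^-\mid\tau\in o^-\}$ and $\{\tau^+\mid\tau\in o^+\}$. The first lies in $K_{p_0}$ and the second in $K_{p_M}$. No option set contains a link.

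The hypergraph $H=H_r(\Gamma)$ has vertex set $V(G)\times[r]\times[6r]$. We write $\hat v=\{v\}\times[r]\times[6r]$. There are three kinds of edges:

- *station edges* $K_i\times\{c\}\times[6r]$, for each position $i$ and each *colour* $c\in[r]$;
- *option edges* $X\times[r]\times[6r]$, for each non-empty option set $X$;
- *pair edges*, which are all two-element subsets of $\hat u\cup\hat v$, where $u=v$ or $uv\in E(G)$.

The construction takes polynomial time.

*Proof of Theorem 7, Part 1.* Let $o_1,\dots,o_M$ witness that $\Gamma$ is passable. In every copy, treat each tie $\tau$ with window $[a,b]$ as follows. If $\tau\in o_m^-$ for all $m\in[a,b]$, enlarge the interval of $\tau^-$ to $[p_0,p_b]$. Otherwise enlarge the interval of $\tau^+$ to $[p_{a-1},p_M]$. Now adjacent vertices of $G$ always have intersecting intervals. We obtain a path decomposition of $G$ whose bag at position $i$ consists of the vertices whose new interval contains $i$.

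A vertex of this bag outside $K_i$ is of one of two types:

- a vertex $\tau^-$ with $\tau\in o_m^-$, where $i\in(p_{m-1},p_m]$ in its copy;
- a vertex $\tau^+$ with $\tau\in o_m^+$, where $i\in[p_{m-1},p_m)$ in its copy.

Each type arises from at most one short copy and from the long copy, and within a copy the index $m$ is determined by $i$. So the bag is covered by $K_i$ and at most four option sets. Replacing each $v$ by $\hat v$ gives a TD of $H$ in which every bag is covered by $r$ station edges and at most four option edges. ∎

### 5.2 Decompositions of Width Below $3r$

For the rest of this section, let $(T,\hat B,\lambda)$ be a GHD of $H$ of width less than $3r$. Define
$$B(x)=\{v\in V(G)\mid\hat v\subseteq\hat B(x)\}.$$
We say that a node $x$ *uses* an option set if the corresponding option edge belongs to $\lambda(x)$.

**Lemma 11.** *$(T,B)$ is a TD of $G$. Moreover, each node $x$ has a set $\sigma(x)$ of at most two positions with the following property: every $v\in B(x)$ with $J(v)\cap\sigma(x)=\emptyset$ lies in an option set used by $x$.*

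*Proof.* If $u=v$ or $uv\in E(G)$, then $\hat u\cup\hat v$ is a clique of $H$, so it lies in some bag $\hat B(x)$. The nodes $x$ with $v\in B(x)$ form an intersection of subtrees, which is again a subtree. Hence $(T,B)$ is a TD of $G$.

Since $|\lambda(x)|<3r$, there is a colour $c$ for which $\lambda(x)$ contains at most two station edges. Let $\sigma(x)$ be the set of their positions. The pair edges in $\lambda(x)$ cover fewer than $6r$ vertices. So for each $v\in B(x)$, some vertex of $\{v\}\times\{c\}\times[6r]$ is covered by a station edge of colour $c$ or by an option edge. ∎

Fix the sets $\sigma(x)$. For each position $i$, also fix a node $h_i$ with $K_i\subseteq B(h_i)$. Thus $B(h_i)$ contains the links $i\pm\frac12$, where these exist.

We will repeatedly use the following properties of links. The first follows from Lemma 11. The other two follow from (T1), because the links in any interval form a connected set.

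- Every link $z\in B(x)$ is *held* by a position of $\sigma(x)$, meaning that this position is $z-\frac12$ or $z+\frac12$.
- If $B(u)$ and $B(v)$ both contain a link from some interval, then so does every bag on $uTv$.
- If $B(x)$ contains no link from some interval, then all nodes whose bags do contain one lie in the same component of $T-x$.

**Definition 12.** A node $x$ *guards* slot $m$ of a copy if it lies on $h_{p_0}Th_{p_M}$ and
$$\sigma(x)\cap[p_0,p_M]\subseteq(p_{m-1},p_m).$$

If a tie has $m$ in its window, then the stations of such a node cover neither of its two vertices in that copy. This forces the node to rely on options.

**Lemma 13.** *Suppose that $x_1,\dots,x_M$ guard the slots $1,\dots,M$ of one copy.*

1. *The nodes $x_1,\dots,x_M$ are distinct and occur in this order on the path from $h_{p_0}$ to $h_{p_M}$.*
2. *For every tie $\tau$ with window $[a,b]$, the node $x_a$ uses an option set containing $\tau^-$, or the node $x_b$ uses an option set containing $\tau^+$.*

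*Proof.* (1) Let $m<m'$. Since $x_{m'}$ lies on $h_{p_0}Th_{p_M}$, its bag contains a link from $(p_0,p_M)$. This link is held by a position in $[p_0,p_M]$, and hence by a position in slot $m'$. So it lies in $(p_m,p_M)$. The bag of $h_{p_M}$ also contains a link from $(p_m,p_M)$. The bag of $x_m$ contains none, because $\sigma(x_m)$ avoids $[p_m,p_M]$. Hence $x_{m'}$ and $h_{p_M}$ lie in the same component of $T-x_m$, as required.

(2) Choose a node $y$ with $\tau^-,\tau^+\in B(y)$, and let $y'$ be the median of $y$, $h_{p_0}$ and $h_{p_M}$. Then $\tau^-$ lies in every bag on $h_{p_0}Ty'$, and $\tau^+$ lies in every bag on $y'Th_{p_M}$. Since $a\le b$, part (1) gives $\tau^-\in B(x_a)$ or $\tau^+\in B(x_b)$. Now $J(\tau^-)=[p_0,p_{a-1}]$ avoids $\sigma(x_a)$, and $J(\tau^+)=[p_b,p_M]$ avoids $\sigma(x_b)$. The statement follows from Lemma 11. ∎

### 5.3 A Fully Guarded Copy (Theorem 7, Part 2)

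The two sizes of copies come into play in the next statement.

**Theorem 14.** *There is a copy in which every slot is guarded by some node.*

*Proof.* Assume that every short copy has a slot that no node guards. We show that every slot of the long copy is guarded.

In each block $[s,t]$, fix an unguarded slot. Call the unique position $\beta$ in that slot the *barrier* of the block. Then $s<\beta<t$, and
$$\text{no node $x$ on $h_sTh_t$ satisfies }\ \sigma(x)\cap[s,t]\subseteq\{\beta\}.\tag{$*$}$$

**Claim 15.** *No bag contains links $a<b$ such that $[a,b]$ contains two blocks.*

*Proof of the claim.* Suppose that $a,b\in B(u)$ and $a<s<t<t'<b$, where $[s,t]$ and $[t,t']$ are consecutive blocks with barriers $\beta$ and $\beta'$. Let $x$ be the median of $u,h_t,h_\beta$, and let $x'$ be the median of $u,h_t,h_{\beta'}$. Both lie on $uTh_t$. We assume that $x$ lies on $uTx'$. The other case is the mirror image, with the roles of the two blocks exchanged.

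The node $x$ then lies on each of the paths $uTh_\beta$, $h_\beta Th_t$ and $uTh_{\beta'}$. So $B(x)$ contains a link from each of the intervals
$$[a,\beta),\qquad(\beta,t),\qquad(\beta',b].$$
The third link is held by a position $j\ge\beta'>t$. The first two can only be held by positions that are at most $t$. Since $|\sigma(x)|\le2$, one position holds both of them, and it must be $\beta$. Thus $\sigma(x)=\{\beta,j\}$, and in particular $\sigma(x)\cap[s,t]=\{\beta\}$.

It follows that $B(x)$ contains no link from $[a,s)$. Both $B(u)$ and $B(h_s)$ contain such a link, so $u$ and $h_s$ lie in the same component of $T-x$. As $x$ lies on $uTh_t$, it also lies on $h_sTh_t$. This contradicts $(*)$. ◁

Now fix a slot of the long copy. Let $[s,t]$ be the middle one of its seven blocks, so that the slot is $(s-3\ell,t+3\ell)$. Let $\beta$ be the barrier of $[s,t]$, and let $x$ be the median of $h_0$, $h_L$ and $h_\beta$. We show that $x$ guards the slot. It lies on $h_0Th_L$, so it suffices to prove that $\sigma(x)$ is contained in the slot.

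Since $x$ lies on $h_0Th_\beta$ and on $h_\beta Th_L$, its bag contains links $a<\beta<b$. By Claim 15, every link in $B(x)$ lies in $(s-2\ell,t+2\ell)$. Any position that holds one of these links is therefore inside the slot.

Suppose that $\sigma(x)$ contains a position outside the slot. Then its other position holds every link in $B(x)$, including $a$ and $b$, and so equals $\beta$. Hence $\sigma(x)\cap[s,t]=\{\beta\}$, and $B(x)$ contains no link from $(0,s)$ or from $(t,L)$. Consequently $h_0$ and $h_s$ lie in one component of $T-x$, and so do $h_t$ and $h_L$. These two components are different, because $x$ lies on $h_0Th_L$. So $x$ lies on $h_sTh_t$, which contradicts $(*)$. ∎

*Proof of Theorem 7, Part 2.* By Theorem 14, there are nodes $x_1,\dots,x_M$ that guard the slots of one copy. For each option set of this copy that $x_m$ uses, put into $O_m$ one option that defines it. Then $|O_m|\le|\lambda(x_m)|<3r$. By Lemma 13(2), the sequence $O_1,\dots,O_M$ is a $3r$-schedule. ∎

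## 6 Discussion & Future Work

**The additive term.** The bounds $3k-12$ and $3k+1$ settle the asymptotic ratio, but they leave small values of $k$ open. The loss of 12 comes from the four option edges, which are paid for in Part 1 of Theorem 7 and not counted in Part 2.

Theorem 2 also determines the cost of monotonicity in the robber and marshals game. The monotone game needs exactly $\mathit{hw}(H)$ marshals [9]. The number $\mathit{mw}(H)$ needed without monotonicity satisfies $\mathit{mw}\le \mathit{ghw}$ and $\mathit{hw}\le3\,\mathit{mw}+1$ [3]. So this factor 3 is tight as well.

**The right constant for fractional hypertree width.** The factor 6 is the product of a factor 3 from the recursion and a factor 2 from rounding. We do not know whether either is necessary. Our lower bound does not carry over directly, because a fractional cover can spread small weights over many options.

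**Small intersections.** The hypergraphs in Theorem 1 have large intersections, and this cannot be avoided: for fixed $k$, ghw can be checked exactly in polynomial time when intersections have size $O(\log n)$ [7].

Under the Exponential Time Hypothesis, however, the gap of Theorem 1 already appears at polylogarithmic intersection size. The reduction maps a 3-SAT formula of size $N$ to a hypergraph of size at most $N^c$, where $c$ depends on $k$. Adding one disjoint edge with $2^{\lceil\sqrt N\rceil}$ vertices preserves ghw and makes all intersections at most $(\log_2 n)^{2c}$. A polynomial algorithm for these instances would solve 3-SAT in time $2^{O(\sqrt N)}$.

Our results do not determine the best FPT ratio when the intersection size is a parameter, as it is in [14].

## A On Schedules of Chords (Theorem 6)

Apply Proposition 4 with $\varepsilon=1/q^2$, and consider an instance with variables $1,\dots,\nu$, where $\nu\ge2$. For $i<i'$, let $P_{ii'}\subseteq\Sigma\times\Sigma$ be the set of pairs of values that satisfy all constraints on $i$ and $i'$. If there is no such constraint, then $P_{ii'}=\Sigma\times\Sigma$. Put $h=q+1$, and define a chord $\Gamma$ as follows.

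- The slots are the words $m=m_1\cdots m_h\in[\nu]^h$, numbered in lexicographic order.
- The options are the pairs $(m,f)$, where $m$ is a slot and $f\in\Sigma^h$. We think of $f_j$ as a value for the variable $m_j$.
- Let $a<b$ be slots, and let $j$ be the first index at which they differ, so that $a_j<b_j$. For all $X,Y\subseteq\Sigma$ with $(X\times Y)\cap P_{a_jb_j}=\emptyset$, there is a tie $\tau=(a,b,X,Y)$ with window $[a,b]$.

For this tie we set
$$\begin{aligned}
\tau\in(m,f)^-&\iff a\le m\le b\ \text{ and }\ (m_j\ne a_j\text{ or }f_j\notin X),\\
\tau\in(m,f)^+&\iff a\le m\le b\ \text{ and }\ (m_j\ne b_j\text{ or }f_j\notin Y).
\end{aligned}$$
Since $h$ and $|\Sigma|$ are constants, $\Gamma$ can be built in polynomial time. Theorem 6 follows from the next two claims.

**Claim 16.** *If some assignment $\varphi$ satisfies all constraints, then $\Gamma$ is passable.*

*Proof.* For each slot $m$, let $o_m=(m,(\varphi(m_1),\dots,\varphi(m_h)))$. Consider a tie $\tau=(a,b,X,Y)$, with $j$ as above. We have $(\varphi(a_j),\varphi(b_j))\in P_{a_jb_j}$, so $\varphi(a_j)\notin X$ or $\varphi(b_j)\notin Y$. In the first case $\tau\in o_m^-$ for all $m\in[a,b]$. In the second case $\tau\in o_m^+$ for all $m\in[a,b]$. ◁

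**Claim 17.** *If $\Gamma$ has a $q$-schedule $(O_m)_m$, then some assignment satisfies at least a $1/q^2$ fraction of the constraints.*

*Proof.* Let $u$ be a word over $[\nu]$ of length at most $h$. We say that a slot $m$, or an option $(m,f)$, is *below* $u$ if $u$ is a prefix of $m$. Define
$$\mu(u)=\max_{\text{slots }a\text{ below }u}\ \bigl|\{o\in O_a\mid o\text{ is below }u\}\bigr|.$$
This is an integer between $0$ and $q$, and it does not increase when $u$ is extended.

Starting from the empty word, append a letter that strictly decreases $\mu$ for as long as this is possible. This happens at most $q=h-1$ times. We arrive at a word $u$, of some length $j-1<h$, such that $\mu(ui)=\mu(u)$ for all $i\in[\nu]$.

For each $i\in[\nu]$, choose a slot $a^i$ below $ui$ that attains the maximum in $\mu(ui)$. The set $O_{a^i}$ has exactly $\mu(u)$ options below $ui$, and at most $\mu(u)$ options below $u$. So each of its options below $u$ is in fact below $ui$. Put
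$$X_i=\{f_j\mid (m,f)\in O_{a^i}\text{ is below }u\}.$$
Then $|X_i|\le q$.

Suppose that $(X_i\times X_{i'})\cap P_{ii'}=\emptyset$ for some $i<i'$. The slots $a^i$ and $a^{i'}$ first differ at index $j$, so $\tau=(a^i,a^{i'},X_i,X_{i'})$ is a tie. Take any $(m,f)\in O_{a^i}$. If $m$ is outside the window of $\tau$, then $\tau\notin(m,f)^-$. If $m$ is inside the window, then $m$ is below $u$. In that case $m_j=i$ and $f_j\in X_i$, and again $\tau\notin(m,f)^-$. In the same way, $\tau\notin o^+$ for every $o\in O_{a^{i'}}$. This contradicts the definition of a schedule.

Hence $X_i\times X_{i'}$ meets $P_{ii'}$ for all $i<i'$. In particular, every $X_i$ is non-empty. Give each variable $i$ an independent, uniformly random value from $X_i$. Each constraint is then satisfied with probability at least $1/q^2$, and the claim follows by averaging. ◁

## B Proof of Theorem 2

Let $r=k-4$ and $M=6r$. We define a chord $\Gamma$ with $M$ slots. For each $m\in[M]$, it has ties $\kappa_m$ and $\bar\kappa_m$ with window $[m,m]$, and ties $\pi_m$ and $\bar\pi_m$ with window $[1,M]$. Its options are $o_1,\dots,o_M$, where
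$$o_m^+=\{\kappa_m,\pi_m\}\cup\{\bar\pi_1,\dots,\bar\pi_M\},\qquad
o_m^-=\{\bar\kappa_m,\bar\pi_m\}\cup\{\pi_1,\dots,\pi_M\}.$$
The sequence $o_1,\dots,o_M$ shows that $\Gamma$ is passable. By Theorem 7, the hypergraph $H=H_r(\Gamma)$ has $\mathit{ghw}(H)\le r+4=k$.

Suppose that $H$ has a hypertree decomposition $(T,\hat B,\lambda)$ of width less than $3r$. It is in particular a GHD, so the notation and results of Sections 5.2 and 5.3 apply. By Theorem 14, there are nodes $x_1,\dots,x_M$ that guard the slots of one copy. We work in that copy.

Each $x_m$ lies on $h_{p_0}Th_{p_M}$, so it is an ancestor of $h_{p_0}$ or of $h_{p_M}$. Here a node counts as its own ancestor. One of these two alternatives holds for at least $3r$ indices $m$.

Assume first that at least $3r$ of the nodes $x_m$ are ancestors of $h_{p_M}$, and consider one of them. Let $e_m$ be the option edge defined by $o_m^+$. The vertex $\kappa_m^-$ lies in no option set, and $\kappa_m^+$ lies only in the option set defined by $o_m^+$. So Lemma 13(2) gives $e_m\in\lambda(x_m)$.

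Let $v=\pi_m^+$. Then $\hat v\subseteq e_m$. Also $\hat v\subseteq\hat B(h_{p_M})$, because $v\in K_{p_M}$. The special condition at $x_m$ now yields $v\in B(x_m)$. By Lemma 13(1), the node $x_M$ lies on $x_mTh_{p_M}$, so $v\in B(x_M)$.

The interval $J(v)=\{p_M\}$ avoids $\sigma(x_M)$, and the only option set containing $v$ is the one defined by $o_m^+$. By Lemma 11, $e_m\in\lambda(x_M)$. The edges $e_m$ are distinct for distinct $m$, so $|\lambda(x_M)|\ge3r$. This is a contradiction.

If instead at least $3r$ of the nodes $x_m$ are ancestors of $h_{p_0}$, the same argument applies with the tie $\bar\kappa_m$, the vertex $\bar\pi_m^-$, the set $o_m^-$ and the node $x_1$. We conclude that $\mathit{hw}(H)\ge3r=3k-12$. ∎
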